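\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\md}{\,\mathrm{d}}

\begin{document}

\title[Zeros at the scale of the mean spacing]{Zeros of $L$-functions of arbitrary degree at the scale of the mean spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that, for an automorphic $L$-function of any degree, all but an arbitrarily small proportion of heights lie within a bounded number of mean spacings of the ordinate of a zero. This holds in every interval $[T,T+T^{\theta}]$, and for the Dirichlet twists to a large prime modulus $q$ in every unit interval of height at most $q^N$. Earlier results of this kind require the Riemann hypothesis or mean values close to the critical line, which are available only in low degree. We replace these by a uniform Hopf lemma for subharmonic functions, valid on most horizontal lines. At the central point itself, we show in every degree that almost all twists have a zero of height at most $(\pi/4+o(1))/\log\log q$.
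\end{abstract}

\maketitle

\section{Introduction}

Fix a unitary cuspidal automorphic representation $\Pi$ of $\mathrm{GL}_n$ over $\mathbb{Q}$. Let $q$ be either $1$ or an odd prime not dividing the conductor of $\Pi$, and let $\chi$ be a primitive character modulo $q$. For trivial $\Pi$, the functions $L(s,\Pi\otimes\chi)$ are $\zeta(s)$ and the Dirichlet $L$-functions. Write $\gamma$ for the ordinate of a non-trivial zero $\rho$ of $L(s,\Pi\otimes\chi)$, and put
\[
N(t,h,\chi):=\#\{\rho:|\gamma-t|\le h\},\qquad \Delta(t,\chi):=\min_\rho|\gamma-t|.
\]
Thus $\Delta(0,\chi)$ is the height of the lowest zero. If $S(t,\chi)=\frac1\pi\arg L(\frac12+it,\Pi\otimes\chi)$, $h\le1$, and $t\pm h$ are not ordinates, then
\begin{equation}\label{count}
N(t,h,\chi)=\frac{nh}{\pi}\log q(|t|+2)+S(t+h,\chi)-S(t-h,\chi)+O(1).
\end{equation}
We ask how long a window must be before the change in the argument typically fails to cancel the main term.

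For Dirichlet $L$-functions, Selberg \cite{Sel2} showed that a bounded number of mean spacings is enough: the proportion of $\chi$ with $\Delta(0,\chi)>\beta/\log q$ tends to zero as $\beta\to\infty$. His estimates for the argument cover the heights $|t|\le q^{1/4-\varepsilon}$, and Hiary and Zhao \cite{HZ} have given explicit versions. The corresponding theory for $\zeta(s)$ is due to Selberg \cite{Sel1} and Fujii \cite{Fuj}, and Karatsuba \cite{Kar} studied the argument in intervals of length $T^{27/82+\varepsilon}$. All of this rests on mollified second moments on or near the critical line. The zero-density estimate that they provide is also known for holomorphic cusp forms \cite{Luo}. In higher degree it has to be assumed, as in \cite{BH}. For $n\ge3$ it is not known in general that almost all zeros lie within a small fixed distance of the critical line.

The generalized Riemann hypothesis (GRH) removes the difficulty. Following Hughes and Rudnick \cite{HR}, Zhao \cite{Z1,Z2} obtained from it explicit proportions of characters with a low zero, and bounds for the mean square of the argument at all heights up to $q^N$. Without GRH or a density estimate, what is available is the method of Littlewood \cite{Lit} and Siegel \cite{Sie}, sharpened by Hall and Hayman \cite{HH}. It gives $\Delta(t,\chi)\ll1/\log\log\log q(|t|+20)$.

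Our main result reaches the mean spacing in every degree, with no hypothesis. Let $\mathbb{P}$ denote probability when $\chi$ is uniform among the primitive characters modulo $q$ and $t$ is uniform in $[T,T+H]$.

\begin{theorem}\label{thm1}
For all $N,\varepsilon>0$ there is $\beta=\beta(\Pi,N,\varepsilon)$ with the following property. If $H\ge1$, $|T|\le(qH)^N$, and $qH$ is sufficiently large in terms of $\Pi,N,\varepsilon$, then
\[
\mathbb{P}\left[\Delta(t,\chi)>\frac{\beta}{\log qH}\right]\le\varepsilon.
\]
\end{theorem}

\begin{remark}
The scale is best possible. There are $O(H\log qH)$ ordinates in $[T-1,T+H+1]$, so the complementary event has probability $O(\beta)$ as $\beta\to0$. The case $T=0$, $H=1$ concerns the low-lying zeros of the twists. To our knowledge the theorem is new even for $n=1$, when $N$ is large.
\end{remark}

Taking $q=1$ gives a statement about a single $L$-function.

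\begin{corollary}\label{cor1}
Let $\theta>0$, $T^\theta\le H\le T$, and let $\psi(T)\to\infty$ arbitrarily slowly. The gaps between consecutive ordinates of $L(s,\Pi)$ in $[T,T+H]$ that are longer than $\psi(T)/\log T$ have total length $o(H)$. Moreover, $[T,T+H]$ contains $\gg_{\Pi,\theta}H\log T$ ordinates that are pairwise at least $1/\log T$ apart.
\end{corollary}

\begin{proof}
At least half of a gap longer than $4\beta/\log H$ lies in the exceptional set of Theorem~\ref{thm1}, which proves the first assertion. For the second, take $\varepsilon=1/2$ and a maximal set of ordinates with the stated separation. Intervals of length $O(1/\log T)$ about its members cover a set of measure at least $H/2-O(1)$.
\end{proof}

The main term of \eqref{count} also gives the true order of magnitude at all larger scales at once.

\begin{corollary}\label{cor2}
In the setting of Theorem~\ref{thm1} there is $C=C(\Pi,N,\varepsilon)$ such that, with probability at least $1-\varepsilon$,
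\[
C^{-1}h\log qH\le N(t,h,\chi)\le Ch\log qH\qquad\text{for all } h\in[C/\log qH,\,1].
\]
The lower bound holds for the number of distinct ordinates.
\end{corollary}

\begin{proof}
The upper bound is the Hardy--Littlewood maximal inequality for the counting measure of the ordinates. For the lower bound, apply Theorem~\ref{thm1} with $T-1$, $T$ and $T+1$, and then the maximal inequality to its exceptional set. Outside an event of probability $O(\varepsilon)$, that set occupies at most half of $[t-h/2,t+h/2]$ for every $h\le1$. If $h\ge2\beta/\log qH$, the rest of this interval is covered by intervals of length $2\beta/\log qH$ centred at ordinates in $[t-h,t+h]$.
\end{proof}

Theorem~\ref{thm1} involves an average over the height. At a prescribed height, such as $t=0$, we do not reach the mean spacing, but we remove one logarithm from Siegel's bound for almost all twists.

\begin{theorem}\label{thm2}
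Let $N,\varepsilon>0$, let $q$ be a large prime, and let $|t|\le q^N$. All but $O_{\Pi,N,\varepsilon}(q/\log q)$ primitive characters modulo $q$ satisfy
\[
\Delta(t,\chi)\le\frac{\pi/4+\varepsilon}{\log\log q}.
\]
\end{theorem}

For comparison, the bound known under GRH for the lowest zero of an individual Dirichlet $L$-function has the same shape with constant $\pi/2$; see \cite{Z2}.

We close the introduction with the idea behind Theorem~\ref{thm1}. If $M$ is a short mollifier, then $F=LM-1$ is very small far to the right. Move left along the line of height $t$ until $|F|$ reaches $1$ or the critical line is near. A density estimate would say where this happens. We make no attempt to locate the point. We show instead that the transition is usually abrupt, taking place over a distance $O(1/\log qH)$, which is impossible if there are no zeros nearby.

The abruptness is a general property of subharmonic functions (Proposition~\ref{hopf}). The stopping points form a curve, which may be rough at every scale. Subharmonicity of $\log|F|$ forces harmonic measure from its left to dominate a multiple of harmonic measure from its right. On the other hand, the logarithm of their ratio has mean zero with respect to height (Lemma~\ref{balance}). Together these facts limit the roughness. The principle that comparable harmonic measures on the two sides of a curve force tangents is due to Bishop, Carleson, Garnett and Jones \cite{BCGJ}. We need a version that is uniform and refers to Lebesgue measure on heights. Its proof uses the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, and one step is close in spirit to work of Jones and Poltoratski \cite{JP}. A different link between the horizontal and vertical distribution of zeros was found by Maynard and Pratt \cite{MP}.

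\section{Preparations and lemmas}

\subsection{The $L$-function and its mollifier}
Here and in Section~3, implied constants may depend on $\Pi$ and $N$. Put $L(s)=L(s,\Pi\otimes\chi)$, $\LL=\log qH$ and $X=e^{\LL/4}$, and write $-L'/L(s)=\sum_m\Lambda_\Pi(m)\chi(m)m^{-s}$.

We use the following standard facts; see \cite[Chapter 5]{IK} and \cite[\S2]{RS}. The local roots of $\Pi$ at $p$ have modulus less than $p^{1/2}$, and the gamma factors have no poles in $\Re s\ge1/2$. The function $L$ is entire, apart from one possible pole when $q=n=1$, from which we always stay far away. It is bounded by a power of $q(|\Im s|+2)$ in any fixed right half-plane, and $N(t,1,\chi)\ll\log q(|t|+2)$. Away from zeros, the functional equation and the Hadamard product give
\begin{align}
\Re\frac{L'}{L}\Big(\frac12+it\Big)&=-\frac n2\log q(|t|+2)+O(1),\label{FE}\\
\Big(\frac{L'}{L}\Big)'(s)&=-\sum_\rho\frac1{(s-\rho)^2}+O(1)\qquad(\Re s\ge1/2).\label{Had}
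\end{align}
Finally, the simple pole of $L(s,\Pi\times\widetilde\Pi)$ gives
\begin{equation}\label{RS}
\sum_m\frac{|\Lambda_\Pi(m)|^2}{m^{1+\eta}}\ll\eta^{-2}\qquad(\eta>0).
\end{equation}

Fix a smooth non-increasing $W$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, in the Gevrey class of order $5/4$. Repeated integration by parts shows that
\begin{equation}\label{W}
\widetilde W(w):=-\int W'(u)e^{uw}\md u\ll\exp\big(\Re w-|w|^{3/4}\big)\qquad(\Re w\le1).
\end{equation}
Define
\begin{gather*}
P(s)=\sum_{2\le m\le X}\frac{\Lambda_\Pi(m)\chi(m)}{m^s\log m},\qquad e^{-P(s)}=\sum_m\frac{c(m)\chi(m)}{m^s},\\
M(s)=\sum_m\frac{c(m)\chi(m)}{m^s}W\Big(\frac{\log m}{\LL}\Big),\qquad F(s)=L(s)M(s)-1.
\end{gather*}
We have $|c(m)|\le d_n(m)m^{1/2}$. The Dirichlet coefficients of $F$ are $O(m)$ and vanish for $m\le X$. Hence, for large $\LL$,
\begin{equation}\label{Fbound}
|F(s)|\le e^{-\LL}\quad(\Re s\ge8),\qquad |F(s)|\le e^{O(\LL)}\quad(\Re s\ge-16,\ |\Im s|\le|T|+H+40).
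\end{equation}

Given $(\chi,t)$, we use the local coordinate $z=x+iy$ defined by
\begin{equation}\label{local}
s=\frac12+it+\frac z\LL.
\end{equation}

\begin{lemma}\label{moll}
Let $A\ge1$. Outside an event of probability $O(A^{-2})$,
\begin{equation}\label{tame}
\Big|\frac{\mathrm dP}{\mathrm dz}\Big|\le Ax^{-4/3}|z|^{2/3}\qquad\text{whenever }x\ge1.
\end{equation}
If $H=1$, this also holds for each fixed $t$, with only $\chi$ random. If \eqref{tame} holds, $x$ is large in terms of $A$, and $|y|\le x/2$, then $M\ne0$ and
\begin{equation}\label{logM}
\frac{\mathrm d}{\mathrm dz}\log M\ll_Ax^{-2/3},\qquad\frac{\mathrm d^2}{\mathrm dz^2}\log M\ll_Ax^{-2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Write $p(z)=P(s)$. One of $q$ and $H$ is at least $X^2$. Orthogonality of characters or the mean value theorem for Dirichlet polynomials, together with \eqref{RS}, shows that $|p'(z)|^2$ has expectation $O(x^{-2})$. Therefore
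\[
Z=\iint_{x\ge1/2}|p'(z)|^2x^{2/3}(1+|y|)^{-4/3}\md x\md y
\]
has expectation $O(1)$. The mean value inequality on the disc of radius $x/2$ about $z$ gives $|p'(z)|^2\ll Zx^{-8/3}|z|^{4/3}$ for $x\ge1$. Markov's inequality now gives the first two assertions.

Assume \eqref{tame}, and let $x\ge2$, $|y|\le x$ and $\Re w=-x/2$. Join $z$ to $z+w$ by moving a distance $|w|$ to the right, then vertically, then to the left. Integrating \eqref{tame} along this path gives $p(z+w)-p(z)\ll A|w|^{2/3}$. By Mellin inversion, a contour shift and \eqref{W},
\[
M(s)e^{P(s)}=1+\frac1{2\pi i}\int_{(-x/2)}e^{p(z)-p(z+w)}\widetilde W(w)\frac{\mathrm dw}{w}=1+O_A(e^{-x/2}).
\]
Now \eqref{logM} follows from \eqref{tame} and Cauchy's estimates on unit discs.
\end{proof}

\subsection{Harmonic functions on the two sides of a graph}
Until the end of Section~2, $z=x+iy$ is an arbitrary complex variable. A \emph{profile} is a function $g:\mathbb R\to\mathbb R$ that equals $2$ outside a bounded interval and consists of finitely many pieces, each smooth up to its endpoints. At a jump, $g$ takes the larger value. The graph $x=g(y)$, completed by horizontal segments at the jumps, is a curve $\Gamma_g$. Let $\Omega_g^+$ and $\Omega_g^-$ be the domains to its right and to its left.

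Let $m_g^\pm$ be the positive harmonic function in $\Omega_g^\pm$ that vanishes on $\Gamma_g$ and equals $\pm x+O(1)$. It is the real part of a conformal map onto the right half-plane. Extended by zero, it is continuous and subharmonic in $\mathbb C$. Away from the break points, let $G_g^\pm(y)$ be the boundary value of $|\nabla m_g^\pm|$ at $g(y)+iy$, and put
\[
r_g(y)=\log\big(G_g^-(y)/G_g^+(y)\big).
\]
By the maximum principle, $m_g^+$ is non-decreasing and $m_g^-$ is non-increasing in $x$. Also, if $\tilde g\ge g$, then
\begin{equation}\label{mono}
m_{\tilde g}^+\le m_g^+,\qquad m_{\tilde g}^-\ge m_g^-,\qquad r_{\tilde g}\ge r_g\ \text{ almost everywhere on }\{\tilde g=g\}.
\end{equation}

\begin{lemma}\label{balance}
For every profile $g$, the function $r_g$ is integrable and $\int_{\mathbb R}r_g(y)\md y=0$.
\end{lemma}

\begin{proof}
The functions $k^\pm=\pm(\partial_x-i\partial_y)m_g^\pm$ are holomorphic in $\Omega_g^\pm$ and have positive real part. By reflection in the line $x=2$, they equal $1+O(|z|^{-2})$ at infinity. At a corner of $\Gamma_g$, their moduli are comparable to powers of the distance to the corner \cite[Theorem 3.9]{Pom}. Cauchy's theorem therefore gives $\int_{\Gamma_g}\log k^\pm\md z=0$. On $\Gamma_g$, both $k^+$ and $k^-$ are positive multiples of the conjugate of the unit normal pointing into $\Omega_g^+$. Subtracting, we get $\int_{\Gamma_g}\log|k^-/k^+|\md z=0$. Take imaginary parts.
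\end{proof}

Besides Koebe's theorems and Harnack's inequality, we need three tools.

The first is Beurling's estimate (see \cite[Chapter III]{GM}): Brownian motion crosses an annulus with radii $a<b$ without meeting a given continuum joining its two circles with probability $O((a/b)^{1/2})$.

The second is the monotonicity formula \cite[Lemma 5.1]{ACF}. Let $u_1,u_2\ge0$ be continuous and subharmonic in a disc $B(p,\varrho)$, with $u_1u_2=0$ and $u_1(p)=u_2(p)=0$. Then $a^{-4}\prod_{j=1}^2\iint_{B(p,a)}|\nabla u_j|^2$ is non-decreasing in $a$. Suppose that near $p$ the $u_j$ are positive and harmonic on the two sides of a smooth arc, with boundary gradients of size $G_j$ at $p$. Comparing $a\to0$ with $a=\varrho/2$ and using Caccioppoli's inequality, we obtain
\begin{equation}\label{ACF}
G_1G_2\ll\varrho^{-2}\sup u_1\,\sup u_2.
\end{equation}

The third concerns a horizontal half-strip $\mathcal S$ of width $h$ with vertical end $x_0+iJ$. Its \emph{centre} $z_{\mathcal S}$ is the point of its axis at distance $h$ from the end. Put $e_J(y)=\dist(y,\partial J)$.

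\begin{lemma}\label{strip}
Let $m\ge0$ be harmonic in $\mathcal S$ and continuous on $\overline{\mathcal S}$.
\begin{enumerate}
\item[(i)] If $m\ge V$ on a horizontal ray running the full length of $\overline{\mathcal S}$, then $m(z_{\mathcal S})\gg V$.
\item[(ii)] $m(x+iy)\gg m(z_{\mathcal S})\,e_J(y)\,|x-x_0|/h^2$ for $|x-x_0|\le h/2$.
\item[(iii)] If $m$ vanishes on the end and increases along horizontal lines away from it, then $|\nabla m(x_0+iy)|\ll m(z_{\mathcal S})\,h/e_J(y)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each long side has harmonic measure $\gg1$ at $z_{\mathcal S}$, and one of them cannot be reached without meeting the ray. This gives (i). For (ii), use Harnack's inequality near $z_{\mathcal S}$ and compare $m$ with Green's function of $\mathcal S$. For (iii), Harnack's inequality gives $m\ll m(z_{\mathcal S})h/e_J(y)$ at the point of height $y$ at distance $h$ from the end. The same bound then holds at distance $e_J(y)/2$. Now use the Poisson formula in the half-disc of radius $e_J(y)$ about $x_0+iy$.
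\end{proof}

\subsection{A Hopf lemma on most horizontal lines}

\begin{proposition}\label{hopf}
For all $C_0\ge1$ and $\varepsilon>0$ there is $\delta\in(0,1)$ with the following property. Let $v$ be continuous and subharmonic in $\{x>-2,\ |y|<4\}$, with
\[
v\le C_0,\qquad v\ge0\ \text{ for }x=0,\qquad v\le-1\ \text{ for }x\ge1.
\]
Put $x_v(y)=\max\{x:v(x+iy)\ge0\}$. Then for all $y\in[-1,1]$ outside a set of measure at most $\varepsilon$, and all $0<\tau<\delta$, there is a point $z$ with
\[
|z-x_v(y)-iy|\le\tau/\delta\qquad\text{and}\qquad v\le-\tau\ \text{ on }z+[0,\infty).
\]
\end{proposition}

In the proof, implied constants depend only on $C_0$ unless indicated by a subscript.

\begin{proof}
\emph{Step 1: smoothing.} The function $v^*(z)=\max\{-1,\sup_{a\ge0}v(z+a)\}$ is continuous, subharmonic and non-increasing in $x$. Convolve it with a smooth radial probability density supported in a disc of small radius $\kappa$, add $\kappa(2-x)$, and call the result $u$. On $x\ge-1$, $|y|\le3$, this function is smooth and subharmonic, with
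\[
\partial_xu<0,\qquad u\le2C_0,\qquad u\ge v^*\ \ (x\le2),\qquad u\le-1/2\ \ (x\ge3/2).
\]
Its zero set is a smooth graph $x=x_u(y)\in(0,3/2)$, and $x_u(y)\to x_v(y)$ for each $y$ as $\kappa\to0$.

It suffices to prove the conclusion for $u$, with $\delta$ independent of $\kappa$. Indeed, let $\kappa\to0$ along a sequence. By Fatou's lemma, every $y$ outside a set of measure $\varepsilon$ is non-exceptional infinitely often, and a limit of the corresponding points $z$ has $v^*(z)\le-\tau$.

\smallskip
\emph{Step 2: the basic inequality.} Let $f$ be the profile equal to $x_u$ on $(-2,2)$ and to $2$ elsewhere. We omit the subscript $f$ from $m^\pm,G^\pm,\Omega^\pm,\Gamma$. Let $g_0$ and $g_1$ be the profiles equal to $0$ and $3/2$ respectively on $(-2,2)$, and to $2$ elsewhere. Then $g_0\le f\le g_1$.

Since $m^+\le x$ in $\Omega^+$, the maximum principle gives
\begin{equation}\label{right}
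u\le-m^+/4\qquad\text{in }\Omega^+\cap\{x<2\}.
\end{equation}
On the boundary of $\Omega^-\cap\{-1<x<3/2,\ |y|<3\}$ we have $u\le0$, except where $x=-1$ or $|y|=3$, and there $m^-\ge m_{g_0}^-\gg1$. So $u\le Cm^-$ in this region, with $C\ll1$. Comparing normal derivatives on the graph, we find $C_1\ll1$ such that
\begin{equation}\label{flux}
G^+(y)\le C_1G^-(y)\qquad(|y|<2).
\end{equation}
In particular, $C_1m^--m^+$ is subharmonic in $|y|<2$.

For $|y|>2$ we have $r_f\ge r_{g_0}$. Hence the negative part of $r_f$ has integral $O(1)$. By Lemma~\ref{balance} and \eqref{mono}, there is $C_2\ll1$ such that
\begin{equation}\label{budget}
\int_{\{g>f\}}r_g(y)\md y\le C_2\qquad\text{for every profile }g\ge f.
\end{equation}
We shall twice bound a set of heights by raising $f$ near it in a way that makes $r_g$ large.

\smallskip
\emph{Step 3: deep points are rare.} Let $D$ be large. Call $y\in[-1,1]$ \emph{deep} if it is interior to an interval $J=[a,b]$ with $\min\{f(a),f(b)\}>f(y)+D|J|$. We claim that the deep points have measure $O(1/D)$.

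Take such $y$ and $J$. Put $h=|J|<2/D$ and $x_1=\min\{f(a),f(b)\}$. Choose a regular value $x_0$ of $f$ with $f(y)<x_0<x_1-Dh$. Let $g_J$ be the profile equal to $\max\{f,x_0\}$ on $J$ and to $f$ elsewhere. Put $V=\max_{y'\in J}m^+(x_1-4h+iy')>0$.

The function $m_{g_J}^+$ vanishes on three sides of the rectangle $[x_0,x_1-4h]+iJ$ and is at most $V$ on the right side. Separation of variables gives
\begin{equation}\label{deepup}
G_{g_J}^+\ll Ve^{-D}e_J/h^2\qquad\text{on }\{g_J>f\}.
\end{equation}

Let $J'$ be the union of $J$ with the components of $\{f>x_1-8h\}$ containing $a$ and $b$. In the region $x_1-8h<x<x_1$, $|y|<2$, consider
\[
C_1m^-\mathbf 1_{\{y\in J'\}}-m^+\mathbf 1_{\{y\in J\}}.
\]
Locally it equals $C_1m^--m^+$, or $C_1m^-$, or $0$, so it is subharmonic. It is non-negative at $x_1-4h+ia$, so its integral over the disc of radius $3h$ about that point is non-negative. The function $m^+\mathbf 1_{\{y\in J\}}$ is itself subharmonic in the region, so its integral over this disc is at least $\pi h^2V$. The disc therefore contains a point $z^*$ with $\Im z^*\in J'$ and $m^-(z^*)\gg V$.

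The same lower bound holds for $m_{g_J}^-$ on the ray to the left of $z^*$. If $J''$ is the convex hull of $J\cup\{\Im z^*\}$, then $|J''|\le4h$ and $(-\infty,x_0)+iJ''\subset\Omega_{g_J}^-$. Lemma~\ref{strip}(i) and (ii) give $G_{g_J}^-\gg Ve_J/h^2$ on $\{g_J>f\}$. With \eqref{deepup}, this shows that $r_{g_J}\ge D-O(1)$ on that open set.

Cover a compact set of deep points by finitely many of these open sets, and let $g$ be the maximum of the corresponding $g_J$. By \eqref{mono}, $r_g\ge D-O(1)$ almost everywhere on $\{g>f\}$. The claim follows from \eqref{budget}.

\smallskip
\emph{Step 4: the conformal map.} Let $\Phi$ map $\{\Re w>0\}$ conformally onto $\Omega^+$, with $m^+(\Phi(w))=\Re w$. Then $\Re\Phi'>0$, and $\Phi(w)=w+c+O(1/w)$ at infinity. Put $y(\xi)=\Im\Phi(i\xi)$ and define measures on $\mathbb R$ by
\[
\mathrm d\nu=\mathrm dy(\xi),\qquad\mathrm d\mu=|\Phi'(i\xi)|^{-2}\md\nu.
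\]
Their Poisson integrals are $\Re\Phi'$ and $\Re(1/\Phi')$, since the singularities at the corners are integrable. Hence, for $\tau>0$ and $\lambda\ge1$, the interval $I=[\xi-\lambda\tau,\xi+\lambda\tau]$ satisfies
\begin{equation}\label{pois}
\nu(I)\ll\lambda^2\tau\Re\Phi'(\tau+i\xi),\qquad\mu(I)\ll\lambda^2\tau/|\Phi'(\tau+i\xi)|.
\end{equation}

Where $|y(\xi)|>2$ we have $|\Phi'(i\xi)|=1/G^+\le1$, because $m^+\ge x-2$. The measure $\mathrm d\nu-\mathrm d\xi$ therefore has positive part of mass at most $4$. Its total mass is zero, so its total variation is at most $8$. Moreover
\[
\Phi'(w)=1+\frac1\pi\int\frac{\mathrm d\nu(\xi)-\mathrm d\xi}{w-i\xi}.
\]
Put $\Phi^*(\xi)=\sup_{\tau>0}|\Phi'(\tau+i\xi)|$. The weak type $(1,1)$ inequality for the maximal Cauchy integral gives
\begin{equation}\label{weak}
|\{\xi:\Phi^*(\xi)>R\}|\ll1/R\qquad(R\ge2).
\end{equation}

Let $\eta>0$ be small. We shall find $R\ge2$, bounded in terms of $\eta$ and $C_0$, such that
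\begin{equation}\label{goal}
\nu\{\xi:|y(\xi)|\le1,\ \Phi^*(\xi)>R\}\ll\eta.
\end{equation}
This proves the proposition. The left side is the Lebesgue measure of a set of heights. At any other height $y(\xi)\in[-1,1]$ and for $\tau<1/(8R)$, the point $z=\Phi(4\tau+i\xi)$ is within $4R\tau<1/2$ of $\Phi(i\xi)$, and $u(z)\le-\tau$ by \eqref{right}.

Take $D=1/\eta$. We shall choose large constants $\lambda,\lambda',B,R$, in that order. By Step 3 we need only consider those $\xi$ in \eqref{goal} for which $y(\xi)$ is not deep. For each of them choose $\tau=\tau(\xi)$ with
\[
|\Phi'(\tau+i\xi)|=R,\qquad\text{and put }d=R\tau.
\]
The integral formula for $\Phi'$ shows that $d\ll1$.

First consider the $\xi$ with $\Re\Phi'(\tau+i\xi)\le\eta R$. By Vitali's lemma, choose disjoint intervals $[\xi_j-\tau_j,\xi_j+\tau_j]$ whose fivefold dilates cover these points. Koebe's distortion theorem gives $\Phi^*\gg R$ on each interval, so $\sum\tau_j\ll1/R$ by \eqref{weak}. By \eqref{pois}, these points have $\nu$-measure $O(\eta)$. From now on we may therefore assume that
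\begin{equation}\label{mass}
\frac1\pi\int\frac{\tau\md\mu(\xi')}{\tau^2+(\xi-\xi')^2}=\Re\frac1{\Phi'(\tau+i\xi)}>\frac\eta R.
\end{equation}

\smallskip
\emph{Step 5: localizing \eqref{mass}.} Let $Y(\xi)$ be the set of $\xi'$ such that $|\xi'-\xi|\le\lambda\tau$ and $|\Phi'(\sigma+i\xi')|\le\lambda'R$ for all $0<\sigma\le\tau$. We claim that, for suitable $\lambda$ and $\lambda'$ depending only on $\eta$,
\begin{equation}\label{Y}
\mu(Y(\xi))\ge\eta\tau/R.
\end{equation}

Suppose that the range $|\xi'-\xi|>\lambda\tau$ contributes more than $\eta/(4R)$ to \eqref{mass}. For $\tau\le\sigma\le\lambda\tau$, comparison of Poisson kernels and the Schwarz--Pick lemma give, respectively,
\[
\Re\frac1{\Phi'(\sigma+i\xi)}\ge\frac{\eta\sigma}{8d},\qquad\frac1{|\Phi'(\sigma+i\xi)|}\le\frac\sigma d.
\]
Thus $\Re\Phi'(\sigma+i\xi)\ge\eta d/(8\sigma)$. Integrating, and using Koebe's theorem, we see that $z_1=\Phi(\lambda\tau+i\xi)$ satisfies
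\[
\Re z_1\ge f(y(\xi))+\tfrac18\eta d\log\lambda,\qquad\dist(z_1,\Gamma)\ll d/\eta.
\]
The point $\Phi(i\xi)$ divides $\Gamma$ into two arcs, each of harmonic measure $1/2$ at $z_1$. By Beurling's estimate, both come within $O(d/\eta)$ of $z_1$. We obtain heights $a\le y(\xi)\le b$ with
\[
b-a\ll d/\eta,\qquad\min\{f(a),f(b)\}\ge\Re z_1-O(d/\eta).
\]
If $\log\lambda$ is a large multiple of $\eta^{-3}$, this makes $y(\xi)$ deep, a contradiction.

Next let $|\xi'-\xi|\le\lambda\tau$ and $\xi'\notin Y(\xi)$. By \eqref{pois}, there is $\sigma\le\tau$ with $\mu([\xi'-5\sigma,\xi'+5\sigma])\ll\sigma/(\lambda'R)$. Vitali's lemma shows that all such $\xi'$ together have $\mu$-measure $O(\lambda\tau/(\lambda'R))$. If $\lambda'$ is a large multiple of $\lambda/\eta$, they contribute at most $\eta/(4R)$ to \eqref{mass}. This proves \eqref{Y}.

Call $\xi$ \emph{sharp} if $|\Phi'(i\xi')|<R/B$ on a subset of $Y(\xi)$ of positive $\mu$-measure.

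\smallskip
\emph{Step 6: sharp points are rare.} Let $\xi$ be sharp. Since $\mu$ gives no mass to corners or horizontal segments, we may choose $\xi'\in Y(\xi)$ with $|\Phi'(i\xi')|<R/B$ such that $p=\Phi(i\xi')$ is a smooth point of the graph. The preimages of the segments $[3/2,2]\pm2i$ have length $\gg1$, because $m^+\ge m_{g_1}^+$. On the other hand $|\xi'-\xi|\ll\lambda/R$. So $|\Im p|<2$ if $R$ is large. By \eqref{flux}, both $G^+$ and $G^-$ are $\gg B/R$ at $p$.

Put $z'=\Phi(\tau+i\xi')$ and $d'=\dist(z',\Gamma)$. By Koebe's theorems, $d'\asymp_\eta d$. Let $\varrho=c_0d'$ with $c_0$ a small absolute constant, and let $U^\pm$ be the component of $\Omega^\pm\cap B(p,\varrho)$ adjacent to $p$.

We have $m^+\le\tau$ on $U^+$. Otherwise $U^+$ would contain a path whose preimage joins $i\xi'$ to the line $\Re w=\tau$. Brownian motion from $\tau+i\xi'$ meets that preimage before leaving the half-plane with probability $\gg1$. But by Beurling's estimate, Brownian motion from $z'$ reaches $B(p,\varrho)$ before $\Gamma$ with probability $O(c_0^{1/2})$.

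Applying \eqref{ACF} to the functions $m^\pm\mathbf 1_{U^\pm}$, we find a point $z^*\in U^-$ with
\begin{equation}\label{hot}
m^-(z^*)\gg\frac{\varrho^2}{\tau}\Big(\frac BR\Big)^2\gg_\eta B^2\tau.
\end{equation}

The arc $\Phi([0,\tau]+i\xi')$ joins $p$ to $z'$ and has length at most $\lambda'd$, since $\xi'\in Y(\xi)$. Let $\mathcal K$ be its union with the closed disc of radius $d'/2$ about $z'$. Let $J$ be the interval of heights of points of $\mathcal K$, and put $x_0=d+\max_{\mathcal K}\Re z$. Then $f<x_0$ on $J$, and
\begin{equation}\label{J}
|J|\asymp_\eta d,\qquad x_0-\Re p\ll_\eta d,\qquad\dist(y(\xi),J)\le|y(\xi)-y(\xi')|\ll_\eta d.
\end{equation}
The last estimate uses \eqref{pois}. Let $g_J$ be the profile equal to $x_0$ on $J$ and to $f$ elsewhere.

Since $U^-$ is connected, $f\ge\Re p-\varrho$ at all heights between $\Im p$ and $\Im z^*$. With $J''$ the convex hull of $J\cup\{\Im z^*\}$, the domain $\Omega_{g_J}^-$ therefore contains the two half-strips
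\[
(-\infty,\Re p-\varrho)+iJ''\qquad\text{and}\qquad(-\infty,x_0)+iJ.
\]
By \eqref{hot}, monotonicity and Lemma~\ref{strip}(i), we have $m_{g_J}^-\gg_\eta B^2\tau$ at the centre of the first. Harnack's inequality and \eqref{J} carry this bound to the centre of the second. Lemma~\ref{strip}(ii) then gives
\[
G_{g_J}^-\gg_\eta B^2\tau e_J/d^2\qquad\text{on }J.
\]

On the other side, $m^+(z')=\tau$. Use Harnack's inequality first in the tube $B(z',d'/2)+[0,\infty)\subset\Omega^+$ and then in the half-strip $(x_0,\infty)+iJ$. It shows that $m_{g_J}^+\le m^+\ll_\eta\tau$ at the centre of this half-strip. By Lemma~\ref{strip}(iii),
\[
G_{g_J}^+\ll_\eta\tau d/e_J^2\qquad\text{on }J.
\]
Thus $r_{g_J}\ge2\log B-3\log(d/e_J)-O_\eta(1)$ on $J$. For large $B$ it follows that $\int_Jr_{g_J}\md y\ge|J|\log B$.

For any finite disjoint family of these intervals $J$, apply \eqref{budget} to the maximum of the $g_J$. By \eqref{mono}, we get $\sum|J|\le C_2/\log B$. By \eqref{J} and Vitali's lemma, the sharp points have $\nu$-measure $O_\eta(1/\log B)$. Fix $B$, independently of $R$, so that this is at most $\eta$.

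\smallskip
\emph{Step 7: choosing $R$.} Put $E_R=\{\xi':R/B\le|\Phi'(i\xi')|\le\lambda'R\}$. If $\xi$ is not sharp, then $Y(\xi)\subset E_R$ up to a $\mu$-null set. Hence \eqref{Y} gives
\[
\nu\big(E_R\cap[\xi-\lambda\tau,\xi+\lambda\tau]\big)\ge(R/B)^2\mu(Y(\xi))\ge\eta d/B^2.
\]
On the other hand, $\nu([\xi-5\lambda\tau,\xi+5\lambda\tau])\ll\lambda^2d$ by \eqref{pois}. By Vitali's lemma, the remaining points $\xi$ have $\nu$-measure $O(\lambda^2B^2\eta^{-1}\nu(E_R))$.

Let $R$ run through the values $R_0(2B\lambda')^j$, $1\le j\le j_0$, where $R_0>B$ is large enough for the earlier steps. The sets $E_R$ are disjoint and lie in $\{|y(\xi)|\le2\}$. One of them therefore has $\nu(E_R)\le4/j_0$. Taking $j_0=\lceil\lambda^2B^2\eta^{-2}\rceil$ proves \eqref{goal}.
\end{proof}

\section{Proofs of Theorems~\ref{thm1} and \ref{thm2}}

\subsection{Proof of Theorem~\ref{thm1}}
It is enough to bound the probability by $O(\varepsilon)$. We choose constants $A,\delta,K,\beta$ in that order, and then let $\LL$ be large.

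First discard the $t$ with $|t|<\varepsilon H$. For the others, $\log q(|t|+2)\ge\LL+\log\varepsilon$, and any pole of $L$ is far away. Take $A=1/\varepsilon$. By Lemma~\ref{moll} and the Hardy--Littlewood maximal inequality, outside an event of probability $O(\varepsilon)$ we have both \eqref{tame} and
\begin{equation}\label{max}
N(t,h,\chi)\le A\LL h\qquad(0<h\le1).
\end{equation}

Cover the remaining range of $t$ by $O(H)$ intervals $[t_0-8,t_0+8]$. For each of them and each $\chi$, put
\[
v(\zeta)=\frac1\LL\max\Big\{\log\big|F(\tfrac12+it_0+8\zeta)\big|,\ K-8\LL\Re\zeta\Big\},
\]
where $0<K\le\LL$. By \eqref{Fbound}, this function satisfies the hypotheses of Proposition~\ref{hopf} with $C_0$ depending only on $\Pi$ and $N$. In particular, the resulting $\delta$ does not depend on $K$.

Apply the proposition with $\tau=10/\LL$, and put $R=80/\delta$. From now on regard $L$, $M$ and $F$ as functions of the coordinate $z$ in \eqref{local}. Outside a further event of probability $O(\varepsilon)$, there are a real number $x_*\ge K$ and a point $z_1$ such that
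\begin{equation}\label{front}
|z_1-x_*|\le R,\qquad|F|\le e^{-10}\ \text{ on }z_1+[0,\infty),
\end{equation}
and such that either $x_*=K$ or $|F(x_*)|\ge1$.

Take a pair $(\chi,t)$ that has not been discarded, and suppose that $\Delta(t,\chi)>\beta/\LL$. Then $\ell=\log L$ is holomorphic for $x\ge0$, $|y|\le\beta/2$. In this region, \eqref{Had} and \eqref{max} give
\begin{equation}\label{flat}
\ell''(z)\ll\frac1{\LL^2}\Big(1+\sum_\rho\frac1{(\gamma-t)^2}\Big)\ll\frac A\beta.
\end{equation}

Consider $g=\ell+\log M$ on the disc $|z-x_*|\le2R$. If $K$ and $\beta$ are large in terms of $A$ and $R$, then \eqref{logM} and \eqref{flat} give $|g''|\le e^{-10}R^{-2}$ there. By \eqref{front}, we can choose the branch so that $|g|\le2e^{-10}$ on $[z_1,z_1+R]$. Taylor's formula now gives
\[
|g'(z_1)|\le5e^{-10}/R,\qquad|g(x_*)|\le8e^{-10}.
\]
Hence $|F(x_*)|=|e^{g(x_*)}-1|<1$, which forces $x_*=K$.

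Using \eqref{logM} at $z_1$ and integrating \eqref{flat} from $z_1$ to $0$, we obtain
\[
|\ell'(0)|\le5e^{-10}/R+O_A(K^{-2/3})+O\big(A(K+R)/\beta\big).
\]
This is less than $1/4$ if we take first $K$ and then $\beta$ large enough. But \eqref{FE} gives $\Re\ell'(0)\le-n/2+o(1)$. This contradiction proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm2}}
We use a two-constants argument in the tradition of \cite{Lit,Sie,HH}, after subtracting $P$. Take $H=1$, so that $\LL=\log q$. By Lemma~\ref{moll}, all but $O(q/\LL)$ characters satisfy \eqref{tame} with $A=\LL^{1/2}$. Suppose that one of these has $\Delta(t,\chi)>h$, where $h=(\pi/4+\varepsilon)/\log\LL$.

Let $\eta\in(0,1/4)$ be small in terms of $\varepsilon$, and let implied constants depend on it. By \eqref{Had},
\begin{equation}\label{flat2}
(L'/L)'(s)\ll\LL/h^2\qquad(\Re s\ge1/2,\ |\Im s-t|\le(1-\eta)h).
\end{equation}
Consider $E=L'/L-P'$ on the rectangle
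\[
\tfrac12+\LL^{-1}\le\Re s\le1+\eta,\qquad|\Im s-t|\le(1-\eta)h.
\]
On its right side, \eqref{RS} and the Cauchy--Schwarz inequality give $L'/L\ll1$ and $E\ll X^{-\eta/2}$. Throughout the rectangle, \eqref{tame} and \eqref{flat2} then give $E\ll\LL^3$.

Put $k=\pi/(2(1-\eta)h)$ and $s_1=\frac12+\LL^{-\eta}+it$. Compare the harmonic measure of the right side with the harmonic function $\sinh(k(\Re s-\frac12-\LL^{-1}))\cos(k(\Im s-t))$. At $s_1$, the harmonic measure is at least
\[
\frac{\sinh\big(k(\LL^{-\eta}-\LL^{-1})\big)}{\sinh\big(k(\frac12+\eta)\big)}\ge\LL^{-\eta}e^{-k(1/2+\eta)}\ge\LL^{-1+\eta}.
\]
The last inequality holds for small $\eta$, by the choice of $h$. The two-constants theorem gives
\[
\log|E(s_1)|\le O(\log\LL)-\eta\LL^\eta/8<0.
\]
By \eqref{tame}, $P'(s_1)\ll\LL^{3/2-2(1-\eta)/3}=o(\LL)$. Thus $L'/L(s_1)=o(\LL)$, and \eqref{flat2} gives $L'/L(\frac12+it)=o(\LL)$. This contradicts \eqref{FE}.\qed

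\section{Further remarks}
Automorphy enters only through the facts listed at the start of Section~2. In particular, the Ramanujan conjecture is not needed. The Dedekind zeta-function of any number field has the same properties, so Theorem~\ref{thm1} with $q=1$ and both corollaries hold for it too.

The results have three limitations. The zeros we find need not lie on the critical line. The constant $\beta$ is effective but very large, so we do not improve the conditional constant $1/4$ of \cite{HR,Z1} for Dirichlet $L$-functions. Finally, Proposition~\ref{hopf} says nothing about any prescribed line. We have not been able to prove that $\Delta(0,\chi)\ll1/\log q$ for a positive proportion of twists in every degree.

\end{document}
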